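\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Art}{Art}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Pf}{Pf}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fd}{{\mathfrak d}}
\newcommand{\bbA}{{\mathbb A}}
\newcommand{\bbF}{{\mathbb F}}
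\newcommand{\bbQ}{{\mathbb Q}}
\newcommand{\bbT}{{\mathbb T}}
\newcommand{\bbZ}{{\mathbb Z}}
\newcommand{\Ql}{\overline{\bbQ}_l}
\newcommand{\Fl}{\overline{\bbF}_l}
\newcommand{\br}{\overline{r}}
\newcommand{\brho}{\overline{\rho}}
\newcommand{\bsig}{\overline{\sigma}}
\newcommand{\btau}{\overline{\tau}}
\newcommand{\bchi}{\overline{\chi}}

\title{Automorphy lifting for residually reducible $l$-adic Galois representations, one constituent at a time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We strengthen the automorphy lifting theorem of Allen, Newton and Thorne for residually reducible Galois representations of unitary type. The residual representation is no longer assumed to be automorphic: it is enough that each of its irreducible constituents occur in some non-degenerate automorphic residual representation, of any dimension.
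\end{abstract}

\tableofcontents

\section{Introduction}

This paper proves an automorphy lifting theorem for ordinary, conjugate self-dual representations $\rho : G_F \to \GL_n(\Ql)$, where $F$ is an imaginary CM field and $\brho$ may be reducible. We fix a prime $l > 3$ and an isomorphism $\iota : \Ql \to \mathbb{C}$, and write RACSDC for regular algebraic, conjugate self-dual, cuspidal.

Our starting point is the theorem of Allen, Newton and Thorne \cite[Theorem 1.1]{ANT}, which extends \cite{Tho15}. It asks for an ordinary RACSDC representation of $\GL_n(\bbA_F)$ which has the same residual representation as $\rho$ and is Steinberg at a prescribed place. We replace this by a condition on the individual constituents of $\brho$.

Call a continuous semisimple representation $\bsig : G_F \to \GL_N(\Fl)$ \emph{admissible} if it satisfies the following non-degeneracy conditions, taken from \cite{ANT}.
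\begin{itemize}
\item Each irreducible constituent satisfies $\bsig_j^c \cong \bsig_j^\vee \epsilon^{1-N}$, and the restrictions $\bsig_j|_{G_{F(\zeta_l)}}$ are irreducible and pairwise non-isomorphic.
\item $F(\zeta_l) \not\subset \overline{F}^{\ker \ad \bsig}$, $F \not\subset F^+(\zeta_l)$, and $\bsig(G_F)$ has no quotient of order $l$.
\end{itemize}
Here is our main result.

\begin{theorem}\label{thm_main}
Let $n \geq 2$ be prime to $l$, and let $\rho : G_F \to \GL_n(\Ql)$ be continuous and semisimple. Assume the following.
\begin{enumerate}
\item $\rho^c \cong \rho^\vee \epsilon^{1-n}$.
\item $\rho$ is unramified almost everywhere.
\item $\rho$ is ordinary of some weight $\lambda \in (\bbZ^n_+)^{\Hom(F, \Ql)}$.
\item $\rho|_{G_{F_{v_0}}}^{ss} \cong \oplus_{i=1}^n \psi \epsilon^{n-i}$ for some finite place $v_0 \nmid l$ and unramified character $\psi$.
\item $\brho^{ss} = \brho_1 \oplus \dots \oplus \brho_d$ is admissible and primitive (not induced from a proper subgroup).
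\item For each $i$ there are an integer $N_i \geq 1$, an $\iota$-ordinary RACSDC representation $\pi_i$ of $\GL_{N_i}(\bbA_F)$ with $\overline{r_\iota(\pi_i)}^{ss}$ admissible, and a character $\bchi_i$ with $\bchi_i \bchi_i^c = \epsilon^{N_i - n}$, such that $\brho_i$ is a constituent of $\overline{r_\iota(\pi_i)}^{ss} \otimes \bchi_i$.
\end{enumerate}
Then $\rho \cong r_\iota(\Pi)$ for an $\iota$-ordinary RACSDC representation $\Pi$ of $\GL_n(\bbA_F)$.
\end{theorem}

Hypotheses (1)--(5) are those of \cite[Theorem 1.1]{ANT}. That theorem is the case in which all the $\pi_i$ equal a single representation of $\GL_n(\bbA_F)$, Steinberg at $v_0$. Thorne's level raising theorem \cite[Theorem A]{ThoLR} gives access to the case in which each $\brho_i$ is, up to twist, the whole of $\overline{r_\iota(\pi_i)}$ and each $\pi_i$ is Steinberg at $v_0$. In Theorem \ref{thm_main} there is no condition on $\pi_i$ at the finite places away from $l$, and the $\brho_i$ are not assumed to be automorphic. Their automorphy is the main thing we have to prove.

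\begin{theorem}\label{thm_summand}
Let $\pi$ be an $\iota$-ordinary RACSDC representation of $\GL_N(\bbA_F)$ such that $\overline{r_\iota(\pi)}^{ss}$ is admissible, and let $\btau$ be a direct summand of it of dimension $m \geq 1$. Then there are a soluble CM extension $L/F$, linearly disjoint from any given finite extension, and an $\iota$-ordinary RACSDC representation $\pi'$ of $\GL_m(\bbA_L)$, such that $\overline{r_\iota(\pi')}^{ss}$ is a character twist of $\btau|_{G_L}$.
\end{theorem}

We know of no earlier result which passes from the automorphy of a residual representation to that of its constituents. Applying Theorem \ref{thm_main} to symmetric powers of large degree gives the following cases of the Fontaine--Mazur--Langlands conjecture.

\begin{corollary}\label{cor_sym}
Let $n$ and $\rho$ be as in Theorem \ref{thm_main}, but assume only (1)--(5). Suppose that $[F(\zeta_l):F] > 2$, and that each $\brho_i$ is either a character or a character twist of
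\[ \textstyle\bigotimes_{j=0}^{e-1} \Sym^{a_j} \br_f^{(j)}|_{G_F}, \qquad 0 \leq a_j \leq l-1. \]
Here $f$ is a non-CM, $\iota$-ordinary Hilbert eigenform over $F^+$ of regular weight with $\SL_2(\bbF_{l^e}) \subset \br_f(G_F) \subset \Fl^\times \GL_2(\bbF_{l^e})$, the superscript denotes the $j^{\text{th}}$ Frobenius twist, and $f, e, a_j$ may depend on $i$. Then $\rho$ is automorphic.
\end{corollary}

One expects hypothesis (6) to be superfluous for irreducible, odd $\rho$. We do not prove this. In dimension 2 over totally real fields, where residual automorphy is supplied by Eisenstein series, see the recent work of Dotto and Thorne \cite{DT}.

The first main idea of the proof is a parity argument. We construct characteristic zero points at which the ordinary deformation space looks like a product of nodes, with one branch Steinberg and others reducible. A piece of the module of ordinary automorphic forms is self-dual of generic rank at most one, so it determines a square class on each automorphic branch. This class has even order along the intersection with a neighbouring branch exactly when the module is free along that intersection. Comparing such parities lets us move between branches without Ihara's lemma or the geometry of Shimura varieties.

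The second main idea takes us from an irreducible branch to a reducible one. At an inert place, an even unitary group has two classes of hyperspecial subgroups, and the composite of the Hecke operators between them is the square of a Pfaffian. If both summands have odd dimension, this Pfaffian changes sign under the action of $\mu_2^d$ studied in \cite{ANT}. This forces the reducible branch to be automorphic. Other dimensions are treated by adding characters and comparing parities around a square of four branches.

Several ingredients have older sources. The use of auxiliary places to kill Selmer groups is due to Ramakrishna \cite{Ram} (see also \cite{FKP}), and the plan of raising and then lowering the level to Khare \cite{Kha}. Raising the level at a non-classical point of characteristic zero is the idea of \cite{ThoLR}. Composing a degeneracy map with its adjoint goes back to Ribet \cite{Rib}, and is used without Ihara's lemma in \cite{BG}. The operator at inert places is studied in \cite{LTXZZ}. The comparison around a square is the compatibility of residues familiar from the Gersten--Witt complex.

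The paper is organised as follows. In \S \ref{sec_def} we construct the points described above. In \S \ref{sec_aut} we collect what we need about automorphic forms. The parity argument is in \S \ref{sec_prop}, and the theorems are deduced in \S \ref{sec_end}.

\subsection{Notation}

Our conventions are those of \cite{ANT}; in particular Frobenius elements are geometric. The coefficient field $K$, with integers $\cO$, is enlarged whenever convenient.

A representation $\Pi$ of $\GL_n(\bbA_F)$ is \emph{discrete} if it is regular algebraic and is an isobaric sum of conjugate self-dual cuspidal representations. Such a $\Pi$ is tempered, and has a Galois representation $r_\iota(\Pi)$ satisfying local--global compatibility \cite[Theorem 2.1.1]{BLGGT}. A weight $\lambda$ is \emph{strict} if $\lambda_{\tau,1} > \dots > \lambda_{\tau,n}$ for all $\tau$. If $\Pi$ is $\iota$-ordinary then $r_\iota(\Pi)$ is ordinary, and in strict weight the converse holds (\cite[\S 2.1]{BLGGT}, \cite[Lemma 2.6]{CT}).

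To compare different dimensions, we fix a de Rham character $\omega$ of $G_F$ with $\omega \omega^c = \epsilon^{-1}$ \cite[Lemma A.2.5]{BLGGT}, and from now on twist every $n$-dimensional representation by $\omega^{1-n}$. Thus we write $r(\Pi) = r_\iota(\Pi) \otimes \omega^{1-n}$, conjugate self-duality reads $\rho^c \cong \rho^\vee$, and homomorphisms $r : G_{F^+} \to \cG_n$ have multiplier $\delta_{F/F^+}$. Admissibility, weights and deformation rings are transported along this twist. We always write $\rho$ for $r|_{G_F}$, with the same decorations.

\section{Deformations}\label{sec_def}

In \S\S \ref{sec_def}--\ref{sec_prop} we make the following assumptions, which are arranged by base change in \S \ref{sec_end}.
\begin{itemize}
\item $F/F^+$ is unramified at all finite places. Each $l$-adic place of $F^+$ splits in $F$ and has even degree over $\bbQ_l$.
\item $\omega$ is unramified outside $l$, and $\overline{\omega}$ is trivial on the decomposition groups above $l$.
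\item Every residual representation $\br : G_{F^+} \to \cG_n(\Fl)$ considered has $\brho$ admissible, unramified outside $l$, and trivial on the decomposition groups above $l$.
\end{itemize}
The last condition passes to direct summands. We put $D = n[F^+:\bbQ]$.

\subsection{Families}

The letter $S$ denotes a finite set of places of $F^+$ which split in $F$, containing the set $S_l$ of $l$-adic places. We choose a place of $F$ above each, denote it by the same letter, and write $G_u$ for its decomposition group. Let $R_S = R_S(\br)$ be the universal deformation ring of \cite[\S 3]{ANT}, with the ordinary condition at $S_l$ and no condition at $S - S_l$. It is an algebra over the Iwasawa algebra $\Lambda$, which has dimension $1 + D$ and carries universal inertial characters $\psi^w_1, \dots, \psi^w_n$ for $w \in S_l$.

A split place $v \nmid l$ is \emph{trivial} if $q_v \equiv 1 \bmod l$ and $\brho$, $\overline{\omega}$ are trivial on $G_v$. For such $v \in S$, let $R_S^v$ be the quotient of $R_S$ defined by the Steinberg condition at $v$. We take the ordinary and Steinberg lifting rings to be reduced and $\cO$-flat. Their $\Ql$-points are, respectively, the liftings with an invariant flag with inertial characters $\psi_i^w$, and the liftings as in Theorem \ref{thm_main}(4); see \cite[\S 3.3]{Tho15}.

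A \emph{point} is a closed point $x$ of $\Spec R_S[1/l]$; we arrange that its residue field is $K$. It gives a homomorphism $r_x$. A subscript $x$ on a ring or module denotes the completed localisation. The point is \emph{classical} if its characters $\psi_i^w$ exhibit $\rho_x$ as ordinary of strict weight. A \emph{family} is an integral quotient $A$ of some $R_S$ which is finite over $\Lambda$ and has dimension $1 + D$. Classical points are Zariski dense in any family.

If $\br = \oplus \br_a$, then direct sum, with the flags concatenated, gives a surjection $R_S(\br) \to \widehat{\otimes} R_S(\br_a)$. If the $A_a$ are families for the $\br_a$, then each component of $\widehat{\otimes} A_a$ is a family, which we call a \emph{sum} of the $A_a$. For $r = \oplus r_a$ we write $V_{ab} = \Hom(\rho_a, \rho_b) \oplus \Hom(\rho_b, \rho_a)$, a $G_{F^+}$-stable summand of $\ad r$.

We use the following standard facts.

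(D1) If $\brho$ has $d$ constituents, then $\mu_2^d$ acts on $R_S$ by conjugation, and the ring of invariants is the closed $\Lambda$-subalgebra $P_S$ generated by coefficients of characteristic polynomials. Over an integral quotient of $R_S$, the universal deformation is a direct sum of liftings whose generic fibres are absolutely irreducible on $G_F$ \cite[Proposition 3.2, Lemma 3.5]{ANT}.

(D2) The quotient of $R_S$ defined by the Steinberg condition at any set of trivial places has dimension at least $1 + D$. This follows from the presentation over the local lifting rings (\cite[\S\S 2.2--2.3]{CHT}, \cite[\S 3]{Tho15}), since admissibility gives $H^0(G_{F^+}, \ad \br(1)) = 0$.

(D3) Say $x$ has \emph{generic weight} if $\psi_i^w / \psi_j^w \neq 1, \epsilon$ at $x$ for all $w$ and $i \neq j$. This is an open condition, satisfied by classical points. For such $x$, the ring $R_{S,x}$ pro-represents the deformations of $r_x$ in which the flags deform, and the local problems at $l$ are smooth \cite[\S 3]{Ger}. Presenting $R_{S,x}$ in the same way as in (D2) shows that it has dimension at least $D$. The same holds after restricting, at some places $u \nmid l$, to a component of the lifting ring of $\rho_x|_{G_u}$, as all such components have dimension $n^2$.

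Put $V = \ad r_x$. Our Selmer groups always have the local condition $H^1(G_w, \mathfrak{b}_w)$ at $w \in S_l$, where $\mathfrak{b}_w$ is the stabiliser of the flag. The Greenberg--Wiles formula reads
\begin{equation}\label{eqn_GW}
h^1_\cL(V) - h^1_{\cL^\perp}(V(1)) = D + \sum_{u \in S - S_l} \big( \dim \cL_u - h^0(G_u, V) \big).
\end{equation}
Unless we say otherwise, $\cL_u = H^1(G_u, V)$. The term at $u$ is then $h^0(G_u, V(1))$, and $H^1_\cL(V)$ is the tangent space of $R_{S,x}$. Call $x$ \emph{unobstructed} if it has generic weight and this tangent space has dimension $D$. This is an open condition. It implies that $R_{S,x}$ is regular of dimension $D$ and that $H^0(G_u, V(1)) = 0$ for all $u \in S - S_l$.

(D4) Let $A$ be a family, and consider local conditions which are images of the $H^1$ of $G_u$-stable submodules of $\ad r_A$. On a dense affine open $\Omega \subset \Spec A[1/l]$, the Selmer and dual Selmer groups of the points have constant dimension, and have bases obtained by specialising cocycles defined over $\Omega$. Indeed, Galois cohomology of finite $A$-modules is finitely generated, and is free and compatible with base change over a dense open set \cite[Chapters 3--4]{Nek}.

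(D5) Let $\Gamma \cong \bbZ_l^{[F^+:\bbQ]}$ be the Galois group of the compositum of the anticyclotomic $\bbZ_l$-extensions of $F$. By class field theory, the Frobenius at a split place $u \nmid l$ has infinite order in $\Gamma$. If $A$ is an irreducible component of $R_S$ or $R_S^v$, then its points are stable under twisting by characters of $\Gamma$, because $A[[\Gamma]]$ is a domain. For a component of $R_S$, the same is true if we twist just one summand of $r_A$.

\subsection{Steinberg families}

\begin{lemma}\label{lem_dense}
If the family $A$ is a quotient of $R_S^v$, then $\rho_A(G_F)$ is Zariski dense in $\GL_n$.
\end{lemma}
\begin{proof}
Work over an algebraic closure of the fraction field of $A$, and let $H$ be the identity component of the Zariski closure. It is reductive by (D1), and contains a maximal torus because the $\psi_i^w$ are multiplicatively independent. So $H = \prod_j \GL_{m_j}$. Suppose that $m_1 < n$, and let $L$ be the fixed field of $\rho_A^{-1}(H)$, which is Galois over $F^+$.

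For $w \in S_l$, the group $G_w$ preserves each block of $H$, since a block is determined by the $\psi_i^w$ occurring in it. A Frobenius lift at $v$ also preserves each block, since otherwise two of its eigenvalues would have ratio a non-trivial root of unity. Hence $v$ and the places of $S_l$ split completely in $L$.

Consider the character $\chi = (\det_1)^n (\det \rho_A)^{-m_1}$ of $G_L$, where $\det_1$ is the determinant of the first block. On inertia at a place above $w$, it is a product of non-zero powers of all the $\psi_i^w$. Let $a \in L^\times$ generate a sufficiently divisible power of a prime $u | v$. Then $\chi(\Art_u a)$ is a power of $q_v$. By global reciprocity it also equals $\prod_{w,i} \psi_i^w(\Art_w a_{w,i})$, where each $a_{w,i}$ is a product of non-zero powers of the conjugates $\sigma(a)$, $\sigma \in \Gal(L/F^+)$. As $A$ dominates a component of $\Lambda$, this product can be constant only if every $a_{w,i}$ is a root of unity. That is impossible, because the $\sigma(a)$ generate powers of distinct primes.
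\end{proof}

Say that $(\br, v)$ is \emph{finite} if $R_S^v(\br)$ is finite over $\Lambda$ for every $S$ containing $v$.

\begin{lemma}\label{lem_finite}
If $(\br_1 \oplus \br_2, v)$ is finite, then so is $(\br_1, v)$.
\end{lemma}
\begin{proof}
Let $B$ be an integral quotient of $R_S^v(\br_1)$ killed by the maximal ideal of its Iwasawa algebra. We must show that $B$ is finite. The character $\det \rho_B / \det \brho_1$ is unramified at $l$, so has finite order. It is therefore trivial, as $1 + \fm_B$ is torsion-free.

We claim that $r_B \oplus \br_2$ defines a map $R_S^v(\br_1 \oplus \br_2) \to B$ killing $\fm_\Lambda$. At $l$, the sum of the universal ordinary lifting and a trivial representation is ordinary, as one checks on $\Ql$-points. At $v$, let $n_1$ be the rank of $\br_1$, and pass to the reduced, $\cO$-flat, finite cover of the Steinberg lifting ring which parametrises an $\alpha$ such that Frobenius has eigenvalues $\alpha q_v^i$, $0 \leq i < n_1$. Adding the unramified characters with values $\alpha q_v^i$, $n_1 \leq i < n$, gives a Steinberg lifting of rank $n$. Over $B$ we have $\alpha^{n_1} = 1$, so $\alpha = 1$ and the added characters are trivial. This proves the claim.

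By hypothesis, the image of this map is finite. So the characteristic polynomials of $\rho_B$ are constant, and $B$ is finite by (D1).
\end{proof}

\subsection{Auxiliary places}\label{subsec_aux}

Let $v \nmid l$ be split, put $q = q_v$, and suppose that $\rho_x|_{G_v}$ is unipotently ramified. Its liftings correspond to pairs of matrices $(\Phi, N)$ with $N \Phi = q \Phi N$. Suppose that the eigenvalues $\alpha_i$ of $\Phi$ are distinct at $x$, and that the only relations $\alpha_i = q \alpha_j$ at $x$ are $\alpha_{j+1} = q \alpha_j$ for $j$ in a set $J$. After diagonalising $\Phi$, the only entries of $N$ which can be non-zero are $b_j = N_{j,j+1}$ for $j \in J$, and the equations become
\[ b_j L_j = 0, \qquad L_j = \alpha_{j+1} - q \alpha_j. \]
The components of the lifting ring are thus smooth, each given by the vanishing of one of $b_j, L_j$ for each $j$. If $J = \{1, \dots, n-1\}$, the Steinberg condition is the vanishing of all $L_j$.

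We produce such places by moving $x$ in its family. Let $A$ be a family and $r_A = r_1 \oplus \dots \oplus r_k$ its decomposition as in (D1). Fix $w \in S_l$, and list the $\psi_i^w$ in any order as $\psi_1, \dots, \psi_n$. Each occurs in one summand. We consider three \emph{patterns}.
\begin{enumerate}
\item[(a)] $L_j = \alpha_{j+1} - q\alpha_j$ for $1 \leq j < n$.
\item[(b)] $L_1 = \alpha_2 - q \alpha_1$.
\item[(c)] $L_1 = \alpha_2 - q \alpha_1$ and $L_2 = \alpha_3 - \alpha_2$, where $\psi_1, \psi_2$ occur in $\rho_a$ and $\psi_3$ in $\rho_b$, with $a \neq b$.
\end{enumerate}

\begin{lemma}\label{lem_places}
Fix a pattern and a dense affine open $\Omega \subset \Spec A[1/l]$. There are a point $x \in \Omega$ and a trivial place $v \notin S$ with the following properties, where $q = q_v$.
\begin{enumerate}
\item The eigenvalues of $\rho_A(\Frob_v)$ lie in $A_x$, and can be numbered so that $\alpha_i$ occurs in the same summand as $\psi_i$.
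\item $A_x$ is regular, and the $L_j$ are part of a regular system of parameters. At $x$, no relation $\alpha_i = \alpha_j$ or $\alpha_i = q \alpha_j$ holds except those implied by the equations $L_j = 0$.
\end{enumerate}
Suppose further that $\rho_A(G_F)$ is Zariski dense in $\prod_a \GL_{n_a}$. Let $V' = \ad^0 r_A$ in pattern (b) with $k = 1$, or $V' = V_{ab}$ in pattern (c). Take finitely many cocycles of $G_{F^+,S}$ over $\Omega$, valued in $V'$ or $V'(1)$, whose classes are non-zero at every point. Then we can also arrange:
\begin{enumerate}
\item[3.] At $x$, the value of each cocycle on $\Frob_v$ has a non-zero component in every root space of $V'$, relative to the eigenbasis of $\Frob_v$.
\end{enumerate}
\end{lemma}
\begin{proof}
Shrink $\Omega$ so that it is \'etale over $\Lambda$ and, in the last part, so that $V'$ is absolutely irreducible at each point. Choose integers $m_i$ such that $\alpha_i = q^{m_i}$ satisfies the equations $L_j = 0$ and no further relation as in (2). The weights for which each $\psi_i$ equals $\epsilon^{-m_i}$ on an open subgroup of $I_w$ are Zariski dense in $\Spec \Lambda$, since they are stable under twists of finite order. Choose $x_0 \in \Omega$ of such a weight. Choose $\gamma \in I_w$, close to $1$, with $\epsilon(\gamma)$ of infinite order. The eigenvalues of $\rho_A(\gamma)$ are the $\psi_i(\gamma)$, which have independent differentials. So (1) and (2) hold with $(x_0, \gamma, \epsilon(\gamma)^{-1})$ in place of $(x, \Frob_v, q)$.

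For (3), let $H = \ker(r_{x_0} \times \epsilon)$. The Lie algebra of $G_{F^+,S}/H$ is reductive. It acts non-trivially on $V'$ and $V'(1)$ at $x_0$, since $\gamma$ acts with infinite order. By irreducibility these modules are semisimple with no invariants for the Lie algebra, so its cohomology on them vanishes. By Lazard's comparison theorem, so does the $H^1$ of $G_{F^+,S}/H$. Each of our cocycles $f$ therefore restricts to a non-zero equivariant homomorphism on $H$, whose image spans $V'$. Choose $h \in H$ such that all root components of all the $f(h)$ are non-zero. Since $f(h^m \gamma) = m f(h) + f(\gamma)$ at $x_0$, replacing $\gamma$ by $h^{m!} \gamma$ for large $m$ achieves (3). It preserves (1) and (2), because $h \in H$ and $h^{m!} \to 1$.

Now let $\gamma'$ tend to $\gamma$ in $G_{F,S}$. The characteristic polynomial of $\rho_a(\gamma')$ tends to that of $\rho_a(\gamma)$, which has simple roots at $x_0$. Its roots are therefore analytic functions on a fixed small ball around $x_0$, converging uniformly to those for $\gamma$. By the implicit function theorem, the $L_j$ formed with $\gamma'$ and $\epsilon(\gamma')^{-1}$ have a common zero $x$ tending to $x_0$. All the other conditions are open. By the Chebotarev density theorem we may take $\gamma' = \Frob_v$ with $v$ split.
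\end{proof}

In the situation of (3), the space $H^1(G_v, V')/H^1_{ur}$ at $x$ is a line, dual to $H^1_{ur}(G_v, V'(1))$. A dual Selmer class satisfying (3) spans the latter. So by global reciprocity:
\begin{equation}\label{eqn_nogrowth}
\text{given such a class, adding $v$ to $S$ does not enlarge $H^1_\cL(V')$ at $x$.}
\end{equation}

\begin{lemma}\label{lem_model}
Let $(x, v)$ be as in Lemma \ref{lem_places}, for pattern (a) or (b), and let $J$ index the $L_j$. If $x$ is an unobstructed point of $R_S$, then
\[ R_{S \cup \{v\}, x} \cong K[[(L_j, b_j)_{j \in J}, y_1, \dots, y_{D - |J|}]] / (L_j b_j)_{j \in J}. \]
\end{lemma}
\begin{proof}
The quotient of the left side by the $b_j$ is $R_{S,x} = A_x$. Choosing the $y_i$ to complete a system of parameters gives a surjection from right to left. The right side is reduced, with components of dimension $D$. By (D3), the corresponding quotients of the left side have dimension at least $D$. So the kernel lies in every minimal prime, and is zero.
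\end{proof}

\subsection{Unobstructed sums}

\begin{proposition}\label{prop_unobs}
Let $\br = \br_1 \oplus \dots \oplus \br_k$, with each $\br_a$ of rank at least $2$, and suppose that $(\br, v_0)$ is finite. Then for some $S$ there are families $A_a$, quotients of $R_S^{v_0}(\br_a)$, a sum of which has unobstructed points.
\end{proposition}
\begin{proof}
\emph{The case $k = 1$.} Consider the families $A$ which are quotients of some $R_S^{v_0}$ and generically satisfy $H^0(G_u, V(1)) = 0$ for $u \in S - S_l$, $u \neq v_0$. They exist for $S = S_l \cup \{v_0\}$, by (D2). Let $I \subset \{1, \dots, n-1\}$ be the set of $j$ for which the coordinate $b_j$ at $v_0$ is generically non-zero on $A$. Let $Z_S \subset \Spec R_S^{v_0}[1/l]$ be defined by $b_j \neq 0$ for $j \in I$ and $b_j = 0$ for $j \notin I$. The only deformations of $\rho_x|_{G_{v_0}}$ allowed in $Z_S$ are unramified twists. So the tangent space of $Z_S$ is the Selmer group with $\cL_{v_0} = H^1(G_{v_0}, K \cdot 1)$. Let $t$ be its dimension at a general point of $A$, and $t^\perp$ that of the dual Selmer group. Then $t \geq D$, and \eqref{eqn_GW} gives
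\[ t - t^\perp = D - (n - 1 - |I|). \]
Choose $(S, A)$ with $|I|$ maximal, and then with $t$ minimal. It suffices to show that $t^\perp = 0$. For then $t = D$ and $|I| = n-1$; the latter means that every local deformation at $v_0$ is Steinberg, so a general point of $A$ is unobstructed.

Suppose that $t^\perp > 0$. The scalar summand of $V$ has no dual Selmer group, by (D5) and \eqref{eqn_GW} for $n = 1$. So (D4) gives a non-zero dual Selmer class in $\ad^0 r_A(1)$. By Lemma \ref{lem_dense} we may apply Lemma \ref{lem_places} to it, with pattern (b). We take $x$ to be general, and in particular on no other component of $R_S^{v_0}$. By \eqref{eqn_nogrowth}, the tangent space of $Z_{S \cup \{v\}}$ at $x$ has dimension $t$. The equation $L_1 = 0$ at $v$ cuts this down to $t - 1$.

By (D3) and finiteness, $R^{v_0}_{S \cup \{v\}}$ has a family $A'$ with a branch through $x$ on which $L_1 = 0$. It is generically ramified at $v$, for otherwise it would equal $A$, whereas $L_1 \neq 0$ in the domain $A_x$. Hence $H^0(G_v, V(1)) = 0$ generically on $A'$. By semicontinuity at the other places, $A'$ is one of the families under consideration, and its set $I'$ contains $I$. Thus $I' = I$, and our branch lies in $Z_{S \cup \{v\}}$. At its generic point, the equation $L_1 = 0$ is automatic, since the ramification at $v$ is non-trivial. Semicontinuity for the module of continuous differentials gives $t' \leq t - 1$, a contradiction.

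\emph{The general case.} By Lemma \ref{lem_finite}, each $(\br_a, v_0)$ is finite. We first need a single $S$ for which every $R_S^{v_0}(\br_a)$ has a family with unobstructed points. To get it, run the above argument on tuples $(A_1, \dots, A_k)$ with a common $S$, maximising the sum of the $|I|$ and then minimising the sum of the $t$. When adding $v$ to improve $A_a$, we need $H^0(G_v, \ad r_b(1)) = 0$ generically on the other $A_b$. This can be arranged in the proof of Lemma \ref{lem_places}: the operator $\gamma$ generically has no eigenvalue $1$ on $\ad r_b(1)$, and the same is true of all elements close to $\gamma$.

Among all such $S$ and $A_a$, and all sums $A$ of the $A_a$, minimise the generic dimension $s$ of $\oplus_{a<b} H^1_\cL(V_{ab})$. We must show that $s = 0$. By (D5), $H^0(G_u, V_{ab}(1)) = 0$ generically for $u \in S - S_l$. Applying \eqref{eqn_GW} to $r_a \oplus r_b$, $r_a$ and $r_b$, we find that the Selmer and dual Selmer groups of $V_{ab}$ generically have equal dimension. So if $s > 0$, then for some $a \neq b$ there are a non-zero Selmer class $f$ and a non-zero dual Selmer class for $V_{ab}$, as in (D4). The Zariski closure of $\rho_A(G_F)$ contains a maximal torus and surjects onto each $\GL_{n_a}$, so it is their product. Apply Lemma \ref{lem_places} to these two classes with pattern (c), obtaining $v$ and a general point $x = (x_1, \dots, x_k)$.

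The points other than $x_a$ remain unobstructed for $S \cup \{v\}$. At $x_a$ we have pattern (b). The branch $L_1 = 0$ of Lemma \ref{lem_model} is regular, with $b_1$ as one of its parameters. It is Steinberg at $v_0$, as are all deformations of $r_{x_a}$. So it is a branch of a family $A_a'$ in $R^{v_0}_{S \cup \{v\}}(\br_a)$, whose general point is unobstructed. Let $B$ be the completed tensor product of this branch with the completed local rings at the other points. It is a regular local ring, and a branch of a new sum.

First-order off-diagonal deformations of $r_B$ are classified by a finite $B$-module, namely the sum of the non-trivial $\mu_2^k$-eigenspaces in $\widehat{\Omega}_{R_{S \cup \{v\},x}/K} \otimes B$. By \eqref{eqn_nogrowth} and Lemma \ref{lem_places}(2), its fibre at $x$ has dimension $s$. By minimality its generic rank is at least $s$, so it is free. Hence $f$ extends to a deformation of $r_B$ over $B[\varepsilon]$. At $v$, write it as
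\[ \Phi = \diag(\alpha_i) + \varepsilon \phi, \qquad N = b_1 E_{12} + \varepsilon \nu. \]
The $(1,3)$ entry of $N \Phi = q \Phi N$ gives
\[ b_1 \phi_{23} + \nu_{13} (\alpha_3 - q \alpha_1) = 0. \]
Here $\phi_{23}$ is a unit by Lemma \ref{lem_places}(3), $\nu_{13} \in \fm_B$ because $f$ is unramified at $v$, and $\alpha_3 - q \alpha_1 \in \fm_B$. So $b_1 \in \fm_B^2$, a contradiction.
\end{proof}

\section{Automorphic forms on unitary groups}\label{sec_aut}

\subsection{Multiplicities}

Let $G$ be the unitary group over $F^+$ of the form $\sum x_i x_i^c$ on $F^n$. It is compact at infinity and unramified at all finite places. An \emph{inert level} is a choice of hyperspecial subgroup $K_w$ at each inert place $w$, almost always equal to $G(\cO_{F^+_w})$. For $n$ even there are two conjugacy classes at each $w$: the stabilisers of self-dual lattices, and those of $\varpi_w$-modular lattices.

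Let $\Pi$ be discrete and unramified at the inert places. Write $m(\Pi)$ for the total multiplicity of the automorphic representations $\sigma$ of $G$ which have base change $\Pi$ and a $K_w$-fixed vector for each inert $w$. Every $\sigma$ of strict weight which is spherical at the inert places has such a base change \cite[Corollaire 5.3]{Lab}.

We use the endoscopic classification for generic parameters of pure inner forms of unitary groups (\cite{Mok}, \cite[Theorems 1.6.1 and 1.7.1]{KMSW}); the results assumed in these works are supplied by \cite{AGIKMS} and \cite{HD}. If $\Pi$ has $k$ cuspidal summands, it attaches to each member $\sigma_v$ of a local packet a character $\langle \cdot, \sigma_v \rangle$ of the block scalar group $\mu_2^k \subset \GL_n(\mathbb{C})$. The multiplicity of $\otimes \sigma_v$ is $1$ if the product of these characters is trivial, and $0$ otherwise.

\begin{proposition}\label{prop_mult}
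For any inert level, $m(\Pi) \leq 1$, with equality if $\Pi$ is cuspidal. There is an inert level for which $m(\Pi) = 1$ whenever $\Pi$ is $\iota$-ordinary.
\end{proposition}
\begin{proof}
The packets at split and infinite places are singletons, and an unramified packet has exactly one $K_w$-spherical member. The product character is always trivial on $-1$. This gives the first claim.

At an infinite place $\tau$ the component group is $\mu_2^n$, with basis $e_i$ ordered by the infinitesimal character. For the compact group, $\langle e_i, \sigma_\tau \rangle = \eta_\tau (-1)^i$, where the sign $\eta_\tau$ depends only on normalisations \cite{MR}. If $\Pi$ is $\iota$-ordinary, the positions occupied by a given summand of $\Pi$ are the same for all the embeddings which induce, through $\iota$, a given place of $S_l$. There is an even number of these. So the infinite places together contribute a power of $\det$ which is independent of $\Pi$.

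At an inert place, the centraliser of the unramified parameter is a product of general linear groups, a symplectic group and one orthogonal group. Its component group is therefore detected by $\det$. The character of the $K_w$-spherical member is a power of $\det$ depending only on $K_w$ and the normalisations. For $n$ even it is multiplied by $\det$ when $K_w$ is changed to the other class, as this amounts to changing the Whittaker datum \cite{Kal}.

Thus the product character is $\det^e$, with $e$ independent of $\Pi$. For $n$ odd, its triviality on $-1$ makes $e$ even. For $n$ even, we can make $e$ even by changing one $K_w$.
\end{proof}

We fix an inert level as in the second claim, and call it \emph{standard}.

\subsection{Hecke modules}

We consider levels $U = \prod_{u \nmid l} U_u$ consisting of an inert level, the group $\GL_n(\cO_{F_u})$ at split $u \notin S$, and, at $u \in S - S_l$, either the Iwahori subgroup or a mirabolic congruence subgroup $U_1(u^a)$. A generic representation of conductor $a$ has a unique $U_1(u^a)$-fixed line \cite{JPSS}.

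Let $M(U)$ be the Pontryagin dual of the space of ordinary $K/\cO$-valued forms of tame level $U$, localised at $\br$. Let $\bbT(U)$ be the $\Lambda$-algebra generated by the Hecke operators at split places outside $S$. Let $T(c)$ be the group of diagonal matrices at $l$ which are congruent to $1$ modulo $l^c$. Hida theory gives the following (\cite[\S\S 2.4--2.7, 5.1]{Ger}, \cite[\S 4]{Tho15}).
\begin{itemize}
\item For $c_0$ large enough that all arithmetic stabilisers are trivial, $M(U)$ is finite free over $\Lambda_0 = \cO[[T(c_0)]]$. The map $\Lambda_0[1/l] \to \Lambda[1/l]$ is finite \'etale.
\item $\bbT(U)$ is reduced, and is a quotient of $P_S$.
\item The fibre of $M(U)$ at a classical point is dual to $\oplus_\sigma (\sigma^{l,\infty})^U$, summed over the corresponding ordinary automorphic representations. (The ordinary part of $\sigma_l$ is a line.)
\end{itemize}

We need two kinds of local operator. First, if $U_v$ is the Iwahori subgroup, we have the generators $T_1, \dots, T_{n-1}$ and Bernstein elements $\theta_1, \dots, \theta_n$ of its Hecke algebra. We normalise them so that $\prod (X - \theta_i)$ is the characteristic polynomial of $\rho(\Frob_v)$, and $\theta_{i+1} = q_v \theta_i$ on twists of the Steinberg representation.

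Second, let $n = 2m$, and let $U, U'$ differ only at one inert place $w$, where they are the stabilisers of adjacent lattices of the two types. Let $t, t'$ be the operators between $M(U)$ and $M(U')$ given by the double cosets of the identity. Then
\begin{equation}\label{eqn_tt}
t' t = q^{m^2} \det(1 - \rho(\Frob_w)),
\end{equation}
where $q$ is the residue cardinality of $F_w^+$ and $\Frob_w \in G_F$. Indeed, $t$ and $t'$ are minuscule Hecke operators for the similitude group. Their Satake transforms give $t't = q^{m^2} \prod_{i=1}^m (1 + \beta_i)(1 + \beta_i^{-1})$ if $\Pi_w$ has Satake parameters $\beta_i^{\pm 1}$; see \cite[Appendix B]{LTXZZ}. The composite of $\omega$ with the transfer is $\epsilon^{-1} \delta_{F/F^+}$, so $\omega(\Frob_w) = -q$, and $r(\Pi)(\Frob_w)$ has eigenvalues $-\beta_i^{\pm 1}$.

\begin{lemma}\label{lem_pairing}
$M(U)$ has a perfect $\Lambda_0$-bilinear pairing for which $\bbT(U)$ is self-adjoint, as are the $T_j$ and $\theta_i$ at any Iwahori place. For $U, U'$ as above, the pairings can be chosen so that $t$ and $t'$ are adjoint.
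\end{lemma}
\begin{proof}
For $c \geq c_0$, let $J_c$ be the group of integral matrices at $l$ with $g_{ii} \equiv 1 \bmod l^c$, and $g_{ij} \equiv 0 \bmod l^{c(i-j)}$ for $i > j$. It lies between two of the usual level subgroups with torus part $T(c)$, so has the same ordinary forms as they do. The $\cO$-dual of this space of forms is $M(U)_{T(c)}$.

Complex conjugation of matrix entries, $g \mapsto \overline{g}$, is an automorphism of $G$, equal to inverse transpose at split places. We have $\overline{U J_c} = \xi U J_c \xi^{-1}$ for some $\xi$. We can take $\xi$ diagonal at $l$ and at mirabolic places, equal to the long Weyl element $w_0$ at Iwahori places, and the same for $U$ and $U'$. Then
\[ (f, f') = \sum_{g \in G(F^+) \backslash G(\bbA_{F^+}^\infty) / U J_c} f(g) f'(\overline{g} \xi) \]
is a perfect pairing on $\cO$-valued forms. The adjoint of the double coset of $g$ is that of $\xi^{-1} \overline{g}^{-1} \xi$. So diamond operators, the operators defining the ordinary part, and spherical operators at split places are self-adjoint, while $t, t'$ are adjoint.

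At an Iwahori place, the adjoint of $T_j$ is $T_{n-j}$, and that of a translation $T_\lambda$ is $T_{w_0 \lambda}$. By additivity of lengths, conjugation by one of $T_{w_0}^{\pm 1}$ has the same effect on the $T_j$ and on the $T_\lambda$ with $\lambda$ dominant. Modifying the pairing by this invertible operator makes the $T_j$ and $\theta_i$ self-adjoint.

We obtain a perfect $\cO$-bilinear pairing on $M(U)_{T(c)}$. The formula $\sum_\delta (\delta m, m') [\delta^{-1}]$ turns it into a perfect pairing over $\cO[T(c_0)/T(c)]$ with the required adjointness. The sets of all such pairings are compact and non-empty, and form an inverse system as $c$ varies. Any element of the inverse limit will do.
\end{proof}

\subsection{Automorphic families}

A family $A$ is \emph{automorphic} if $\rho_x \cong r(\Pi)$, with $\Pi$ discrete, for a Zariski dense set of classical points $x$. Let $U$ be the standard inert level together with the groups $U_1(u^{a_u})$, where $a_u$ is the generic conductor of $\rho_A|_{G_u}$. By Proposition \ref{prop_mult}, an automorphic family lies over a component of $\bbT(U)$, on which $M(U)$ has generic rank one. All its classical points are therefore automorphic. Conversely, every prime of $R_S$ over a minimal prime of any $\bbT(U)$ defines an automorphic family.

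We say that $\br$ is \emph{automorphic} if it has an automorphic family. Equivalently, $\brho \cong \overline{r(\Pi)}$ for some $\iota$-ordinary discrete $\Pi$ unramified at the inert places.

\begin{lemma}\label{lem_sums}
\begin{enumerate}
\item A sum of automorphic families is automorphic.
\item If an automorphic family $A$ is an irreducible component of $R_S$, and $r_A = r' \oplus r''$, then $\br'$ is automorphic.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), a classical point of the sum is a sum of classical points. Take the isobaric sum of the corresponding representations, twisted by suitable powers of the conjugate self-dual Hecke character $\omega |\cdot|^{1/2}$.

For (2), fix a classical point, with representation $\rho' \oplus \rho'' = r(\Pi)$. If $\xi$ is a character of $\Gamma$ of finite order, then $\rho' \xi \oplus \rho''$ is a classical point of $A$ by (D5), so equals $r(\Pi_\xi)$ for some discrete $\Pi_\xi$. Comparing Galois representations and using strong multiplicity one for isobaric sums, we get
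\[ \Pi_\xi \boxplus (\Pi_{\xi^{-1}} \otimes \xi) \cong \Pi \boxplus (\Pi \otimes \xi). \]
Hence $\Pi_\xi = (\Pi' \otimes \xi) \boxplus \Pi''$, where $\Pi'$ and $\Pi''$ are sums of cuspidal summands of $\Pi$. For all but finitely many $\xi$, the representations $r(\Pi)$ and $r(\Pi) \otimes \xi$ have no common constituent. For such $\xi$, it follows that $\rho'$ is the summand of $r(\Pi)$ attached to $\Pi'$. So $\rho'$ arises from a discrete twist of $\Pi'$, which is $\iota$-ordinary since $\rho'$ is ordinary of strict weight.
\end{proof}

\section{Propagation of automorphy by parity}\label{sec_prop}

\subsection{The main argument}\label{subsec_parity}

Let $A$ be a family with unobstructed points, and decompose $r_A = r_1 \oplus \dots \oplus r_k$ as in (D1). Apply Lemma \ref{lem_places} with pattern (a), listing first the characters in $\rho_1$, then those in $\rho_2$, and so on. We take $x$ to be unobstructed, with each $\rho_a$ absolutely irreducible at $x$. Put $J = \{1, \dots, n-1\}$, and call $j \in J$ a \emph{junction} if $\alpha_j$ and $\alpha_{j+1}$ belong to different summands.

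Write $R_x$ and $P_x$ for the completed local rings of $R_{S \cup \{v\}}$ and $P_{S \cup \{v\}}$. By Lemma \ref{lem_model}, the branches of $R_x$ are
\[ C_I : \quad L_j = 0 \ (j \in I), \quad b_j = 0 \ (j \notin I), \qquad I \subset J. \]
The branch $C_J$ is Steinberg at $v$. A junction $j$ splits $r_x$ into two summands, each again an unobstructed point with pattern (a). If $j \notin I$, then $C_I$ is the product of the corresponding branches for these two summands, since it contains that product and has the same dimension.

The stabiliser of $x$ in $\mu_2^d$ is the centraliser $\mu_2^k$ of $r_x$, so $P_x = R_x^{\mu_2^k}$ by (D1). This group fixes the $L_j$, preserves the ideals $(b_j)$, and acts trivially on $A_x$. By averaging, we can assume that the $y_i$ are invariant and the $b_j$ are eigenvectors. The action is then by independent sign changes of the $b_j$ at the junctions. Putting $B_j = b_j^2$ at junctions and $B_j = b_j$ elsewhere, we find
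\[ P_x = K[[(L_j, B_j)_{j \in J}, y_1, \dots, y_{D - |J|}]] / (L_j B_j)_{j \in J}. \]
We also write $C_I$ for the branches of $P_x$. Let $\cI$ be the set of $I$ such that $C_I$ is a branch of an automorphic family.

\begin{proposition}\label{prop_parity}
\begin{enumerate}
\item If $I \in \cI$ and $I \subset I'$, then $I' \in \cI$.
\item If $J - \{i\}$ and $J - \{j\}$ lie in $\cI$, then so does $J - \{i, j\}$.
\item Suppose that $k = 2$ and both summands have odd rank, and let $j$ be the junction. If $J \in \cI$, then $J - \{j\} \in \cI$.
\end{enumerate}
\end{proposition}

We first set up the modules used in the proof. For $u \in S - S_l$ we have $H^2(G_u, V) = 0$, so all deformations of $\rho_x|_{G_u}$ are constant on inertia up to conjugacy. They have the same conductor $a_u$. Let $U$ have the standard inert level, the groups $U_1(u^{a_u})$, and the Iwahori subgroup at $v$. Since the $\alpha_i$ are distinct at $x$, we have $M(U)_x = \oplus_{\tau \in S_n} M_\tau$, where $\theta_i$ acts on $M_\tau$ by $\alpha_{\tau(i)}$.

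The generic ranks of the $M_\tau$ can be read off at general classical points. On an automorphic family with branch $C_I$, the representation $\Pi_v$ is the irreducible product of the Steinberg representations attached to the segments determined by $I$. Its Jacquet module consists of the shuffles of these segments, each occurring once. Writing $s_j = (j \ j+1)$, we conclude:
\begin{itemize}
\item $M_1$ has rank $1$ on $C_I$ if $I \in \cI$, and rank $0$ otherwise.
\item $M_{s_j}$ has rank $1$ on $C_I$ if $I \in \cI$ and $j \notin I$, and rank $0$ otherwise.
\end{itemize}

The $M_\tau$ are orthogonal for the pairing of Lemma \ref{lem_pairing}, and free over $\Lambda_x$. The rings $\Lambda_x$ and $P_x$ are Gorenstein of dimension $D$. By local duality, $\Hom_{\Lambda_x}(M, \Lambda_x)$ and $\Hom_{P_x}(M, P_x)$ are both the Matlis dual of $H^D_\fm(M)$, naturally in $M$. So each $M_\tau$ has a perfect $P_x$-valued pairing, with the same adjointness properties.

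By the Bernstein relations, $T_j$ maps $M_1$ into $M_1 \oplus M_{s_j}$, with first component $(q-1)/(1-z)$, where $z = (\alpha_j / \alpha_{j+1})^{\pm 1}$. Let $a_j : M_1 \to M_{s_j}$ be the second component. The relation $(T_j + 1)(T_j - q) = 0$ gives
\begin{equation}\label{eqn_aa}
\langle a_j m, a_j m' \rangle = \frac{(1 - qz)(q - z)}{(1 - z)^2} \langle m, m' \rangle = (\text{unit}) \cdot L_j \langle m, m' \rangle.
\end{equation}

\begin{lemma}\label{lem_node}
Let $M$ be a finite $P_x$-module with a perfect pairing and all generic ranks at most $1$. For a branch $C$ in its support, let $u_C(M)$ be the class of $\langle m, m \rangle$ modulo squares in the function field of $C$, where $m$ spans the generic fibre. Let $\fd$ be a prime divisor of $C$.
\begin{enumerate}
\item If $\fd$ lies on no other branch, then $u_C(M)$ has even order along $\fd$.
\item If $\fd = C \cap C'$, then $u_C(M)$ has even order along $\fd$ if and only if $M$ is free over $P_x$ at $\fd$. In that case $C'$ lies in the support of $M$, and $u_C(M)$, $u_{C'}(M)$ restrict to the same square class on $\fd$.
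\end{enumerate}
\end{lemma}
\begin{proof}
Let $Q$ be the localisation of $P_x$ at $\fd$. Being a dual, $M_\fd$ is torsion-free. In case (1), $Q$ is a discrete valuation ring and $M_\fd$ is free. In case (2), the maximal ideal of $Q$ is $(y, z)$, where $yz = 0$ and $C$ is given by $z = 0$. The module $M_\fd$ is then isomorphic to $Q$, $Q/z$ or $Q/z \oplus Q/y$.

Whenever $M_\fd = Qm$ is free, $\langle m, m \rangle$ is a unit of $Q$, which gives all the assertions for that case. Otherwise, let $m$ generate the summand $Q/z$. Since $\Hom_Q(Q/z, Q) = yQ$, perfectness says that $\langle m, m \rangle$ generates $yQ$. This has order $1$ on $C$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_parity}]
(1) Let $j \notin I$ and $\fd = C_I \cap C_{I \cup \{j\}}$. The module $M_{s_j}$ is supported on $C_I$ but not on $C_{I \cup \{j\}}$, so $u_{C_I}(M_{s_j})$ has odd order along $\fd$. As $L_j$ is a uniformiser of $C_I$ along $\fd$, equation \eqref{eqn_aa} shows that $u_{C_I}(M_1)$ has even order. Hence $M_1$ is free at $\fd$, and $I \cup \{j\} \in \cI$.

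(2) Put $C = C_J$ and $C' = C_{J - \{i\}}$, with $i \neq j$. By the proof of (1), $M_1$ is free along both $C \cap C'$ and $C \cap C_{J - \{j\}}$. The rings of $C$ and $C'$ are unique factorisation domains. So, by Lemma \ref{lem_node}, $u_C(M_1)$ is represented by a unit times a monomial in the $B_h$ with $h \neq i, j$. Similarly $u_{C'}(M_1)$ is represented by a unit times a monomial in the $B_h$ with $h \neq i$. These agree modulo squares on $C \cap C'$, so the exponent of $B_j$ in the second is even. Applying Lemma \ref{lem_node} to the divisor $B_j = 0$ of $C'$ gives $J - \{i, j\} \in \cI$.

(3) Let $w$ be an inert place, and write the image of a Frobenius of $F^+$ at $w$ under the universal deformation over $R_x$ as $(g, 1)\jmath$. Then $\rho(\Frob_w) = g \, {}^t g^{-1}$, so that
\[ \det(1 - \rho(\Frob_w)) = p^2, \qquad p = \frac{\Pf(g - {}^t g)}{\sqrt{\det g}} \in R_x, \]
where the square root is fixed by its value at $x$. Conjugation by $h$ replaces $g$ by $h g \, {}^t h$. Hence $p$ does not depend on the representative of the universal deformation, and $s \in \mu_2^2$ multiplies it by $\det s$. Since the ranks are odd, $p$ changes sign under $b_j \mapsto -b_j$.

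By Lemma \ref{lem_dense}, applied to the family containing $C_J$, and the Chebotarev density theorem, we can choose $w$ such that $p \neq 0$ on $C_J$. There $p$ is $b_j$ times an invariant function. So $p^2$ has odd order in $B_j$, that is, along $\fd = C_J \cap C_{J - \{j\}}$ in $\Spec P_x$.

Let $U'$ be obtained from $U$ by changing the level at $w$ as in \eqref{eqn_tt}, and define $M_1'$ accordingly. The classical points of our family are Steinberg at $v$, hence cuspidal. So $M_1'$ also has rank $1$ on $C_J$, and rank at most $1$ everywhere, by Proposition \ref{prop_mult}. By \eqref{eqn_tt},
\[ \langle t m, t m \rangle = (\text{unit}) \cdot p^2 \langle m, m \rangle. \]
Therefore one of $u_{C_J}(M_1)$, $u_{C_J}(M_1')$ has even order along $\fd$. By Lemma \ref{lem_node}, one of $M(U)$, $M(U')$ is supported on $C_{J - \{j\}}$, which is thus automorphic.
\end{proof}

\subsection{Raising the level}

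\begin{proposition}\label{prop_raise}
If $\br$ is automorphic of rank at least $2$, then it has an automorphic family which is a quotient of $R_S^v$, for some $S$ and some trivial place $v$.
\end{proposition}
\begin{proof}
Choose an automorphic family $A$ for which the number $k$ of summands in (D1) is minimal, and a level $U$ for which $M(U)$ has rank one on $A$.

Suppose that $k > 1$. Apply Lemma \ref{lem_places} with pattern (b), taking $\psi_1, \psi_2$ in different summands. We can assume that the summands are absolutely irreducible at $x$ and that $A_x = \bbT(U)_x = \Lambda_x$. Let $U^*$ be $U$ with Iwahori level at $v$. If every component of $\bbT(U^*)$ through $x$ were unramified at $v$, we would have $\bbT(U^*)_x = \Lambda_x$. The summands $M_1$ and $M_{s_1}$ of $M(U^*)_x$ would then be free of rank one, with perfect pairings. The computation \eqref{eqn_aa} would make $L_1$ a unit times a square, which it is not. So some automorphic family through $x$ is generically ramified at $v$. Its monodromy operator links the eigenlines of $\alpha_1$ and $\alpha_2$, so these lie in the same summand. This family has fewer than $k$ summands, a contradiction.

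Thus $k = 1$, and $A$ has a classical point $y$ with $\rho_y = r(\Pi)$ absolutely irreducible. Admissibility gives $\brho(G_{F(\zeta_{l^\infty})}) = \brho(G_{F(\zeta_l)})$, so $\brho|_{G_{F(\zeta_{l^\infty})}}$ is multiplicity-free with $G_F$-stable constituents. By Clifford theory, $\rho_y|_{G_{F(\zeta_{l^\infty})}}$ is irreducible. Under this hypothesis, \cite[Theorem A]{ThoSel} states that $H^1_f(F^+, \ad r_y) = 0$. We have $H^1_g = H^1_f$, since $\Pi$ is everywhere generic \cite[\S 1]{All}, and ordinary deformations of the same weight as $y$ are de Rham \cite[\S 3.1]{Ger}. So the tangent space at $y$ injects into that of $\Lambda$, and $y$ is unobstructed.

We can now apply \S \ref{subsec_parity} to $A$. We have $\emptyset \in \cI$, so $J \in \cI$ by Proposition \ref{prop_parity}(1).
\end{proof}

Call $\br$ \emph{good} if $\brho$ is primitive, $n \geq 2$ and $l \nmid n$.

\begin{corollary}\label{cor_ANT}
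Let $\br$ be good and automorphic. Then for every trivial place $v$, the pair $(\br, v)$ is finite, and every family which is a quotient of some $R_S^v$ is automorphic.
\end{corollary}
\begin{proof}
Suppose that $\brho$ arises from an $\iota$-ordinary RACSDC representation which is unramified at the inert places and an unramified twist of Steinberg at $v$. Then \cite[Theorem 6.2]{ANT} says that $(\br, v)$ is finite, and \cite[Theorem 6.1]{ANT} says that all classical points of $R_S^v$ are automorphic. By Proposition \ref{prop_raise}, this applies to one trivial place $v$. If $v'$ is another, then the quotient of $R_S^v$ which is also Steinberg at $v'$ has a classical point, by (D2). This point is automorphic, and its component at $v'$, being generic, is an unramified twist of Steinberg. So the same theorems apply to $v'$.
\end{proof}

\subsection{Passing to summands}

\begin{proposition}\label{prop_summand}
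\begin{enumerate}
\item If $\br_1 \oplus \br_2$ is good and automorphic, and both ranks are odd and at least $3$, then $\br_1$ is automorphic.
\item Let $\br_1 \oplus \br_2 \oplus \br_3$ be good, with all ranks at least $2$. If $\br_1$, $\br_3$, $\br_1 \oplus \br_2$ and $\br_2 \oplus \br_3$ are good and automorphic, then $\br_2$ is automorphic.
\end{enumerate}
\end{proposition}
\begin{proof}
In both cases the whole sum $\br$ is automorphic (in (2), by Lemma \ref{lem_sums}(1)). By Corollary \ref{cor_ANT}, $(\br, v_0)$ is finite for any trivial place $v_0$. Proposition \ref{prop_unobs} gives a family $A$ with unobstructed points and $r_A = \oplus r_a$, where $r_a$ lifts $\br_a$ and is generically absolutely irreducible by Lemma \ref{lem_dense}. We apply \S \ref{subsec_parity} to $A$.

In (1), Corollary \ref{cor_ANT} shows that the Steinberg branch $C_J$ belongs to an automorphic family. By Proposition \ref{prop_parity}(3), so does $C_{J - \{j\}}$, where $j$ is the junction. This family is a component of $R_{S \cup \{v\}}$, on which the deformation is a sum of liftings of $\br_1$ and $\br_2$. We conclude by Lemma \ref{lem_sums}(2).

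In (2), let $i < j$ be the junctions. The branch $C_{J - \{i\}}$ is the product of Steinberg branches for $\br_1$ and $\br_2 \oplus \br_3$. It is automorphic by Corollary \ref{cor_ANT} and Lemma \ref{lem_sums}(1). Likewise $C_{J - \{j\}}$ is automorphic. By Proposition \ref{prop_parity}(2), so is $C_{J - \{i,j\}}$, on which a lifting of $\br_2$ is a direct summand. We again conclude by Lemma \ref{lem_sums}(2).
\end{proof}

\section{The main theorems}\label{sec_end}

We return to an arbitrary CM field $F$, keeping the twist by $\omega$.

\begin{lemma}\label{lem_chars}
Let $\bsig$ be admissible. There are characters $\xi_1, \xi_2, \dots : G_F \to \Fl^\times$ with $\xi_i \xi_i^c = 1$ such that each $\bsig \oplus \xi_1 \oplus \dots \oplus \xi_s$ is admissible, and each direct summand of it which contains some $\xi_i$ is primitive.
\end{lemma}
\begin{proof}
By induction it is enough to construct $\xi_1$. Let $N = \dim \bsig$, and let $E/F$ be cut out by $\bsig$ and $\overline{\epsilon}$. Choose $g \in G_F$ with $\bsig(g) = z$ scalar and $\overline{\epsilon}(g) \neq 1$. Choose a prime $p > \max(N+1, l, [E:F])$, and let $m$ be $p$ times the order of $z$. Let $u \nmid 2$ be a split place, unramified in $E$, with $q_u \equiv 1 \bmod m$. By the Grunwald--Wang theorem, there is a character $\xi_0$ of order $m$ which is totally ramified at $u$ and unramified at $u^c$. Put $\xi_1 = \xi_0 / \xi_0^c$.

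This character has order $m$, and its field is linearly disjoint from $E$. So we can modify $g$ to have $\xi_1(g) = z$ as well. It follows that $\bsig \oplus \xi_1$ is admissible.

Suppose that $\bsig' \oplus \xi_1$ is induced from a proper subgroup $H$, where $\bsig'$ is a summand of $\bsig$. By Frobenius reciprocity, $\xi_1 \otimes \Ind_H^{G_F} 1$ is a subquotient of it. Hence some $\bsig_j \otimes \xi_1^{-1}$ is a constituent of a permutation representation of degree at most $N + 1$. This is impossible, as its image has order divisible by $p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_summand}]
If $m = 1$, use the Teichm\"uller lift and class field theory. Suppose that $m \geq 2$, and write $\bsig = \overline{r(\pi)}^{ss} = \btau \oplus \btau'$. Since $l \geq 5$, we can choose $a \geq 2$ and $b \geq 3$ such that $m + a$ and $N - m + b$ are odd, and
\[ l \nmid a(a + m)(2a + m)(N + a + b). \]
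Divide the first $2a + b$ characters of Lemma \ref{lem_chars} into three direct sums $X, X', Y$, of dimensions $a, a, b$. All our residual representations extend to $\cG$-valued homomorphisms with multiplier $\delta_{F/F^+}$. For the summands of $\bsig$, this is because $r(\pi)$ does \cite[Theorem 2.1.1]{BLGGT}, and its constituents modulo $l$ are distinct and conjugate self-dual.

Using \cite[Lemma 4.1.2]{CHT}, choose a soluble totally real extension $L^+/F^+$ such that $L = L^+ F$ satisfies the assumptions of \S \ref{sec_def} for $\bsig \oplus X \oplus X' \oplus Y$, and $\pi_L$ is unramified at the inert places. These are finitely many local conditions. We can also make $L/F$ linearly disjoint from any given finite extension, and so preserve admissibility, primitivity and the cuspidality of $\pi$. We work over $L$ from now on.

By Lemma \ref{lem_sums}(1), the good representations $X$, $X'$ and $(\btau \oplus X) \oplus (\btau' \oplus Y)$ are automorphic. By Proposition \ref{prop_summand}(1), $\btau \oplus X$ is automorphic, and likewise so is $\btau \oplus X'$. Both are good, as is $X \oplus \btau \oplus X'$. By Proposition \ref{prop_summand}(2), $\btau$ is automorphic. Finally, Proposition \ref{prop_raise} shows that it arises from a representation with a Steinberg component, which is necessarily cuspidal.
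\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main}]
Twist $\pi_i$ by the Teichm\"uller lift of the conjugate self-dual character $\bchi_i \overline{\omega}^{N_i - n}$. In our normalisation, $\brho_i$ is then a constituent of $\overline{r(\pi_i)}$. Carry out the previous proof for all the $\pi_i$ with a single field $L$. We can require in addition that $\brho^{ss}|_{G_L}$ be admissible and primitive, and that the places above $v_0$ be trivial.

Each $\brho_i|_{G_L}$ is then automorphic, and so is their sum, by Lemma \ref{lem_sums}(1). By Corollary \ref{cor_ANT} and (D2), this sum arises from an $\iota$-ordinary RACSDC representation of $\GL_n(\bbA_L)$ which is an unramified twist of Steinberg at a place above $v_0$. All the hypotheses of \cite[Theorem 1.1]{ANT} now hold for $\rho|_{G_L}$, so it arises from an $\iota$-ordinary RACSDC representation. It is irreducible, by local--global compatibility above $v_0$. Soluble descent \cite[Lemma 2.7]{Tho15} completes the proof.
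\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_sym}]
We verify hypothesis (6). For characters, take $N_i = 1$. Otherwise put $k = \sum a_j l^j < l^e$. The symmetric power $\Sym^k f$ is cuspidal automorphic by \cite{NT}. A character twist $\pi_i$ of its base change to $F$ is RACSDC \cite[Lemma 4.1.4]{CHT} and $\iota$-ordinary.

In characteristic $l$, the algebraic representation $\Sym^k$ of $\GL_2$ is multiplicity-free. Its constituents have the form $L(k - 2s) \otimes \det^s$, where $L(h)$ is simple of highest weight $(h, 0)$, and each is isomorphic to its dual twisted by $\det^k$. By Steinberg's theorems, $L(k)$ is the tensor product in the statement, and the $L(h)$ with $h < l^e$ are irreducible and pairwise non-isomorphic on $\SL_2(\bbF_{l^e})$.

This group is perfect, so it lies in $\br_f(G_{F(\zeta_l)})$. It has index prime to $l$ in $\br_f(G_F)$, and the projective image has abelianisation of order at most $2$. Together with $[F(\zeta_l):F] > 2$, these facts show that $\overline{r_\iota(\pi_i)}^{ss}$ is admissible. Finally, $\brho_i$ is the twist of one of its constituents by a character $\bchi_i$. That constituent is irreducible on the commutator subgroup of $G_F$, so has no self-twists. Comparing the two conjugate self-dualities therefore gives $\bchi_i \bchi_i^c = \epsilon^{N_i - n}$.
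\end{proof}

\end{document}
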